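\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frako}{\mathfrak{o}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Ebar}{\overline{E}}
\newcommand{\Ehat}{\widehat{E}}
\newcommand{\Etil}{\widetilde{E}}
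\newcommand{\Bhat}{\widehat{B}}
\newcommand{\Btil}{\widetilde{B}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Torsion points on rigid analytic subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin--Mumford and Tate--Voloch theorems for rigid analytic subvarieties of affinoid domains in semiabelian varieties with good reduction. This settles the problem, raised by Serban, of extending such results beyond tori. The special subvarieties which occur are cosets of analytic subgroups and need not be algebraic. The analytic Tate--Voloch property can fail under bad reduction, but for algebraic subvarieties we prove it for every semiabelian variety over every complete extension of $\QQ_p$, with no condition on the residue field.
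\end{abstract}

\maketitle

Let $G$ be a semiabelian variety over a $p$-adic field and let $X$ be a closed subvariety. The position of the torsion points of $G$ relative to $X$ is the subject of two basic statements.
\begin{itemize}
\item
The \emph{Manin--Mumford conjecture}, proved by Raynaud \cite{raynaud} for abelian varieties and by Hindry \cite{hindry} in general, says that the torsion points on $X$ lie on finitely many torsion cosets contained in $X$.
\item
The \emph{Tate--Voloch conjecture} \cite{tate-voloch} says that over $\CC_p$, the remaining torsion points are bounded away from $X$. Tate and Voloch proved it for tori, and Scanlon \cite{scanlon1, scanlon2} proved it when $G$ is defined over a finite extension of $\QQ_p$. See \cite{voloch} and \cite[\S 1.3]{djls} for recent accounts.
\end{itemize}
Both questions make sense when $X$ is only an analytic subvariety of an affinoid domain in $G^{\an}$. For $G = \GG_m^n$ and $X$ cut out in the closed unit polydisc by power series over a finite extension of $\QQ_p$, the Tate--Voloch property is due to Neira \cite{neira}, and a Manin--Mumford theorem is due to Serban \cite[Theorem~1.2]{serban}. Serban also treats formal subschemes of formal groups. For affinoids, he leaves open how to extend the results beyond the multiplicative case, and even how to formulate them \cite[\S 1]{serban}.

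In this paper, we give a formulation and prove it. Let $K$ be any complete algebraically closed extension of $\QQ_p$, and suppose first that the abelian quotient of $G$ has good reduction. Each semiabelian subvariety $B$ of the reduction of $G$ has a tube, consisting of the points which reduce into $B$. Let $H_B$ be the common kernel of the analytic homomorphisms from this tube to $\GG_a$, and call its torsion translates \emph{special subvarieties}. Since $B$ need not lift to characteristic $0$, these need not be algebraic (Example~\ref{exa:nonalgebraic}). For a closed analytic subvariety $X$ of an affinoid domain $U \subseteq G^{\an}$, we prove the following (Theorem~\ref{T:main}).
\begin{itemize}
\item
The torsion points on $X$ lie on finitely many affinoid pieces of special subvarieties, each contained in $X$.
\item
The other torsion points of $U$ are bounded away from $X$.
\end{itemize}
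For arbitrary reduction, the second assertion is false (Example~\ref{exa:toric}), but a weaker form of the first survives (Corollary~\ref{C:any reduction}). It is enough to control algebraic subvarieties, for which we obtain the Tate--Voloch property for every semiabelian variety over every such $K$ (Theorem~\ref{T:algebraic}). The case $K = \CC_p$ is the conjecture in its original form.

The arguments of Scanlon and Serban use the Galois action on torsion points. This is not available here, because the field of definition of $G$ may be dense in $K$. We study instead the points of the Berkovich space $G^{\an}$ at which torsion points accumulate. After tilting, this becomes a problem about approximate solutions of equations in characteristic $p$, which we solve by rescaling with Frobenius. The answer is that every accumulation point is a translate of the Teichm\"uller lift of a scheme-theoretic point in characteristic $p$. We then use Frobenius a second time to show that the ideal of such a point is stable under a space of translation-invariant vector fields. Neither of the two statements above is used as an input.

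Several of the tools have appeared in this subject before. Scanlon and Corpet \cite{corpet} use ultrapowers to turn proximity into incidence. Xie \cite{xie} applies tilting to problems of Manin--Mumford and Tate--Voloch type for lifts of Frobenius, and Qiu \cite{qiu} does so for abelian varieties and Siegel spaces. The dependence of the $p$-adic universal cover only on the reduction is well known \cite{scholze-weinstein, covers}. Slope decompositions of $p$-divisible groups occur in Ziegler's work on the Mordell--Lang problem \cite{ziegler}. Finally, the equations of $H_B$ are abelian integrals, whose vanishing at torsion points is the basis of Coleman's method \cite{coleman}.

\section{Approximate solutions in characteristic $p$}
\label{sec:char p}

We first show that certain approximate solutions of algebraic equations are close to exact solutions of the same shape.

Throughout \S\ref{sec:char p}, let $F$ be a complete algebraically closed field of characteristic $p$, with additive valuation $\val$, valuation ring $\frako_F$ and maximal ideal $\frakm_F$. Assume that $\val(F^\times) = \RR$. Fix a subfield $k \subset \frako_F$ mapping isomorphically to the residue field, and a homomorphism $r \mapsto t^r$ from $\RR$ to $F^\times$ with $\val(t^r) = r$. For $r \in \RR^n$, we obtain $t^r \in \GG_m^n(F)$. All group laws are written additively.

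\begin{defn} \label{D:ultrapower}
Fix a set $I$ and an ultrafilter on it. Limits over $i \in I$, and the phrase \emph{for almost all $i$}, refer to this ultrafilter. The \emph{ultrapower} $F'$ is the ring of bounded families $(a_i)$ in $F$ modulo those with $\val(a_i) \to \infty$. It is a complete algebraically closed extension of $F$. We write $\lim a_i$ for the class of $(a_i)$.
\end{defn}

\begin{remark} \label{R:orthonormal}
In any valued extension of $F$, integral elements whose reductions are linearly independent over $k$ are orthonormal over $F$.
\end{remark}

\begin{defn} \label{D:V}
By a \emph{formal group}, we mean a commutative formal Lie group $H$ over $k$ of finite height. For $v \in H(\frakm_F)$, let $\val(v)$ be the least valuation of a coordinate of $v$. Homomorphisms do not decrease $\val$. Multiplication by $p$ is divisible by Frobenius and divides a power of Frobenius. Hence it is bijective on $H(\frakm_F)$, and
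\[
p \val(v) \leq \val(pv) \leq C \val(v)
\]
for some constant $C$. Thus $H(\frakm_F)$ is a Hausdorff topological $\QQ_p$-vector space.

For the rest of \S\ref{sec:char p}, fix a formal group $H_0$ and a point $h \in H_0(\frakm_F)$. For every formal group $H$, put
\[
V(H) = \{p^{-j} \alpha(h): \alpha \in \Hom(H_0, H),\ j \geq 0\} \subseteq H(\frakm_F).
\]
\end{defn}

\begin{lemma} \label{L:V}
The following statements hold.
\begin{enumerate}
\item[(a)]
The set $V(H)$ is a finite-dimensional $\QQ_p$-subspace. For $c>0$, the set $\{v \in V(H): \val(v) \geq c\}$ is compact.
\item[(b)]
A homomorphism $H \to H'$ maps $V(H)$ to $V(H')$, and does so bijectively if it is an isogeny.
\item[(c)]
The $p$-th power automorphism $\sigma$ of $F$ maps $V(H)$ onto $V(H^{(p)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\ZZ_p$-module $\Hom(H_0,H)$ is finitely generated. The set in (a) is an open $\ZZ_p$-submodule of $V(H)$ containing no line, hence a lattice. Part (b) holds because an isogeny has an inverse up to a power of $p$. Part (c) follows because $\sigma$ acts on points as the relative Frobenius isogeny.
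\end{proof}

The automorphism $\sigma$ does not preserve a semiabelian variety with transcendental moduli, so we must work in families.

\begin{defn} \label{D:admissible}
Let $S$ be a scheme of finite type over $k$, and let $\calA \to S$ be an extension of an abelian scheme by the torus $T = \GG_m^n$. For $s \in S(k)$, every point $P \in \calA_s(F)$ has a unique expression
\[
P = a + v + t^r \qquad (a \in \calA_s(k),\ v \in \widehat{\calA}_s(\frakm_F),\ r \in \RR^n).
\]
Put $\trop(P) = r$ and $P^\circ = a+v \in \calA(\frako_F)$. Write $V_s$ for $V(\widehat{\calA}_s)$. We say that $P$ is \emph{admissible} if $v \in V_s$.
\end{defn}

\begin{defn} \label{D:moved}
Let $(P_i)$ be a family of admissible points, lying over points $s_i \in S(k)$, with $\trop(P_i)$ bounded. There is a $T$-stable affine open $\calU \subseteq \calA$ such that $P_i^\circ \in \calU(\frako_F)$ for almost all $i$; we call it a \emph{chart} for the family. Taking limits of coordinates in a chart defines $\lim P_i \in \calA(F')$.

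Suppose that $\trop(P_i) \to 0$. Then $\lim P_i \in \calA(\frako_{F'})$, and we call the image in $\calA$ of the closed point of $\Spec \frako_{F'}$ the \emph{center} of the family. A family of points $v_i \in V_{s_i}$ is \emph{small} if $\lim \val(v_i) > 0$. Subtracting a small family does not change the center. We say that $(P_i)$ \emph{can be moved into} a closed subset $Z \subseteq \calA$ if there is a small family $(v_i)$ with $P_i - v_i \in Z(F)$ for almost all $i$.

Let $S'$ be the reduced closure of the image of the center in $S$. Since $k$ is trivially valued, every dense open subset of $S'$ contains $s_i$ for almost all $i$. We refer to replacing $S$ by such an open subset as \emph{shrinking} $S$. After shrinking, $k(S)$ is a trivially valued subfield of $F'$.
\end{defn}

We use the following result of Oort and Zink to compare the spaces $V_s$.

\begin{theorem} \label{T:Oort-Zink}
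Let $S$ be a normal integral scheme of finite type over $k$, and let $S^+$ be its normalization in an algebraic closure of $k(S)$. Then any $p$-divisible group over $S$ with constant Newton polygon is isogenous over $S^+$ to the base extension of a $p$-divisible group over $k$.
\end{theorem}
\begin{proof}
See \cite[Corollary~3.2]{oort-zink}, which gives the isogeny already over the perfection of the maximal unramified cover of $S$.
\end{proof}

\begin{lemma} \label{L:rigidity}
Let $(Q_i)$ be a family of admissible points with $\trop(Q_i) \to 0$. Let $Z'$ be the closure of its center, and assume that $Q_i \in Z'(F)$ for almost all $i$. Let $(v_i)$ be a small family, let $r \in \RR^n$, and let $Z \subseteq \calA$ be a closed subset such that
\[
\lim (Q_i + v_i + t^r) \in Z(F').
\]
Then there exist $v_i' \in V_{s_i}$ such that $\val(v_i - v_i') \to \infty$ and $Q_i + v_i' + t^r \in Z(F)$ for almost all $i$.
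\end{lemma}
\begin{proof}
Shrink $S$ so that it is affine and normal and $\calA[p^\infty]$ has constant Newton polygon. By Theorem~\ref{T:Oort-Zink}, there are a formal group $H$ and isogenies $\alpha: H_{S^+} \to \widehat{\calA}_{S^+}$ and $\beta: \widehat{\calA}_{S^+} \to H_{S^+}$ with $\beta\alpha = p^e$ for some $e$.

Let $\calU$ be a chart for $(Q_i)$. Let $R$ be the integral closure of the domain $\calO(Z' \cap \calU)$ in an algebraic closure of its fraction field, and choose an $S$-morphism $\Spec R \to S^+$. Extend evaluation at $Q_i$ to a homomorphism $\epsilon_i: R \to F$. We have
\begin{equation} \label{eq:trivial}
\lim \val(\epsilon_i(c)) = 0 \qquad (c \in R,\ c \neq 0).
\end{equation}
Indeed, this holds on $\calO(Z' \cap \calU)$ by the definition of $Z'$, and any nonzero $c \in R$ is integral over this ring and divides one of its nonzero elements.

Each $\epsilon_i$ determines a $k$-point of $S^+$ over $s_i$, and hence specializations $\alpha_i, \beta_i$ of $\alpha, \beta$. Write $v_i = \alpha_i(u_i)$ with $u_i \in V(H)$. Since $p^e u_i = \beta_i(v_i)$ and $(v_i)$ is small, Lemma~\ref{L:V}(a) shows that the $u_i$ converge to some $u \in V(H)$. Put $v_i' = \alpha_i(u)$. Then $\val(v_i - v_i') \geq \val(u_i - u) \to \infty$.

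Let $f \in \calO(\calU)$ vanish on $Z$, and write it as a finite sum $\sum_\chi f_\chi$ of eigenvectors for $T$. For $Q \in \calU(R)$ the tautological point and $y$ a system of coordinates on $H$, expand
\[
f_\chi(Q + \alpha(y)) = \sum_\nu c_{\chi,\nu} y^\nu \in R[[y]].
\]
Applying $\epsilon_i$ gives $t^{\langle \chi, \trop(Q_i)\rangle} f_\chi(Q_i^\circ + \alpha_i(y))$, and the second factor has coefficients in $\frako_F$. Let $(b_j)$ be a basis of the $k$-span of all the $c_{\chi,\nu}$. Then for almost all $i$, we have $\val(\epsilon_i(b_j)) \geq -1$ for all $j$ at once. We may therefore rearrange terms to obtain
\[
f(Q_i + v_i' + t^r) = \sum_{\chi,\nu} t^{\langle \chi, r \rangle} u^\nu \epsilon_i(c_{\chi,\nu}) = \sum_j a_j \epsilon_i(b_j),
\]
where the $a_j \in F$ tend to $0$ and do not depend on $i$. The left side has limit $0$ by hypothesis, so $\sum_j a_j \lim \epsilon_i(b_j) = 0$ in $F'$. By \eqref{eq:trivial} and Remark~\ref{R:orthonormal}, all of the $a_j$ vanish. Thus $f(Q_i + v_i' + t^r) = 0$ for almost all $i$. We conclude by letting $f$ run over a finite set of generators of the ideal of $Z \cap \calU$.
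\end{proof}

\begin{theorem} \label{T:moving}
Let $(P_i)$ be a family of admissible points of $\calA$ with $\trop(P_i) \to 0$. Then $(P_i)$ can be moved into any closed subset $Z \subseteq \calA$ containing its center.
\end{theorem}
\begin{proof}
We induct on an upper bound $d$ for the dimensions of the fibers of $Z \to S$, treating all $S$ and $\calA$ at once. The case $d = -1$ is vacuous.

The triple $(S, \calA, Z)$ descends, with the same bound $d$, to a finitely generated subring of $k$. It is therefore the restriction to a closed subscheme of the base of a triple defined over $\FF_p$. We may thus assume that $(S,\calA,Z)$ is defined over $\FF_p$. Then $\sigma$ acts on $\calA(F)$, preserves $Z(F)$, and multiplies $\val$ and $\trop$ by $p$. It preserves admissibility by Lemma~\ref{L:V}(c).

Let $e_i \in [0,\infty]$ be the supremum of the set
\[
\{\|\trop(P_i)\|\} \cup \{\val(v): v \in V_{s_i},\ P_i - v \in Z(F)\}.
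\]
If $\lim e_i > 0$, there is nothing more to prove. We assume that $e_i \to 0$ and derive a contradiction.

Choose a chart and generators $f_1,\dots,f_N$ of the ideal of $Z$ in it, all defined over $\FF_p$. Since $Z$ contains the center, $\lim \val(f_j(P_i)) > 0$ for each $j$. It follows that $e_i > 0$ for almost all $i$. Otherwise, for almost all $i$ we would have $e_i = 0$ and $P_i = a_i + v_i$ with $a_i \in Z(k)$ and $v_i \in V_{s_i}$, which is absurd.

Choose integers $n_i$ with $1 \leq p^{n_i} e_i < p$, and put
\[
P_i' = \sigma^{n_i}(P_i), \qquad s_i' = \sigma^{n_i}(s_i), \qquad r = \lim \trop(P_i'), \qquad P' = \lim P_i'.
\]
Since $n_i \to \infty$, we have $\val(f_j(P_i')) \to \infty$, so $P' \in Z(F')$. By the choice of $n_i$,
\begin{equation} \label{eq:not close}
v \in V_{s_i'},\ P_i' - v \in Z(F) \quad \Longrightarrow \quad \val(v) < p.
\end{equation}
Put $P_i'' = P_i' - t^r$, and let $Z'$ be the closure of the center of $(P_i'')$. From now on, we shrink $S$ as needed with respect to this family.

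We first check that $(P_i'')$ can be moved into some closed set $Z''$ with fibers of dimension at most $d$. If $r = 0$, we may take $Z'' = Z$, because $p^{n_i}e_i \geq 1$ while $\trop(P_i') \to 0$.

If $r \neq 0$, let $T_r$ be the smallest subtorus of $T$ whose real cocharacter space contains $r$. Its dimension $m \geq 1$ is the dimension of the $\QQ$-span of the coordinates of $r$. Let $\pi: \calA \to \calA/T_r$ be the projection, so that $\pi(P_i'') = \pi(P_i')$. Let $F_1 \subseteq F'$ be the field generated over $k$ by the coordinates of $P'$. As $P' \in Z(F')$, it has transcendence degree at most $d$ over $k(S)$. Its value group contains the coordinates of $r$, because $P'$ is the sum of a point of $\calA(\frako_{F_1})$ and a point of $T(F_1)$. By Abhyankar's inequality, its residue field has transcendence degree at most $d-m$ over $k(S)$. After shrinking $S$, the closure $Z_1$ of the center of $(\pi(P_i''))$ thus has fibers of dimension at most $d-m$. By induction, $(\pi(P_i''))$ can be moved into $Z_1$. On each fiber, the map of formal groups induced by $\pi$ has multiplicative kernel, so it has a homomorphic section because $k$ is algebraically closed. Hence small families lift along $\pi$, and we may take $Z'' = \pi^{-1}(Z_1)$.

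We next check that $(P_i'')$ can be moved into $Z'$. If the generic fiber of $Z' \to S$ has dimension less than $d$, we shrink $S$ and use induction. Otherwise, move $(P_i'')$ into $Z''$. Almost all of the resulting points lie on one irreducible component of $Z''$. This component contains the center, hence contains $Z'$, hence equals $Z'$ by dimension.

We can now write $P_i' = Q_i + v_i + t^r$ with $(v_i)$ small and $Q_i \in Z'(F)$. By Lemma~\ref{L:rigidity}, there exist $v_i'$ with $\val(v_i - v_i') \to \infty$ and $P_i' - (v_i - v_i') \in Z(F)$ for almost all $i$. This contradicts \eqref{eq:not close}.
\end{proof}

\begin{remark} \label{R:value group}
If $\trop(P_i) = 0$ for all $i$, then the same is true of every family occurring in the proof, and $r = 0$ throughout. In this case, the hypothesis $\val(F^\times) = \RR$ is not needed.
\end{remark}

\section{Teichm\"uller points}
\label{sec:teich}

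We next transfer Theorem~\ref{T:moving} to characteristic $0$. We use Berkovich spaces \cite{berkovich} and the tilting equivalence \cite{scholze1, kedlaya-liu}. The latter identifies perfectoid algebras $R$ over a perfectoid field $K$ with perfectoid algebras $R^\flat$ over $K^\flat$. It comes with a multiplicative map $\sharp: R^\flat \to R$ which induces $R^{\flat\circ}/\varpi^\flat \cong R^\circ/\varpi$ whenever $\varpi \in K$ and $\varpi^\flat \in K^\flat$ satisfy $|p| \leq |\varpi| = |\varpi^\flat| < 1$.

Throughout \S\S\ref{sec:teich}--\ref{sec:vector fields}, let $K$ be a complete algebraically closed extension of $\QQ_p$. Put $F = K^\flat$, and fix a subfield $k \subset \frako_F$ lifting the residue field.

\begin{defn} \label{D:E}
Let $\calE$ be an extension of an abelian scheme over $\frako_K$ by $T = \GG_m^n$. Let $E$ be its generic fiber, let $\Ebar$ be its special fiber, and let $\Ehat$ be the formal group of $\Ebar$. Let $E^\circ \subseteq E^{\an}$ be the generic fiber of the $p$-adic completion of $\calE$; it is a compact analytic subgroup containing all torsion points. Put $\frakg = \Lie E$. The logarithm maps the kernel of reduction to $\frakg$, and has an inverse $\exp$ near $0$.

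Let $\Etil$ be the $k$-scheme $\varprojlim \Ebar$, the transition maps being multiplication by $p$. We write its points as $Q = (Q_0, Q_1, \dots)$. For a semiabelian subvariety $B \subseteq \Ebar$, define $\Bhat$ and $\Btil$ in the same way, and put $T_p B = \ker(\Btil(k) \to B(k))$.
\end{defn}

\begin{defn} \label{D:theta}
The field $k$ is the direct limit of the $k$-algebras $\frako_K/\varpi$. We may therefore fix $\varpi$ with $|p| \leq |\varpi| < 1$ and an isomorphism of group schemes
\[
\calE \otimes \frako_K/\varpi \cong \Ebar \otimes_k \frako_K/\varpi
\]
which is the identity on $T$ and on the special fiber. Let $R$ be a perfectoid $K$-algebra. Points with values in $R^\circ$ or $R^{\flat\circ}$ are understood in the sense of formal schemes. The reduction maps on $\calE(R^\circ)$ and $\Ebar(R^{\flat\circ})$ are surjective by smoothness, and multiplication by $p$ raises the $\varpi$-adic filtration on their kernels. Consequently,
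\[
\Etil(R^{\flat\circ}) \cong \varprojlim \Ebar(R^{\flat\circ}/\varpi^\flat) \cong \varprojlim \calE(R^\circ/\varpi) \cong \varprojlim \calE(R^\circ).
\]
Projecting to the initial term gives a functorial homomorphism
\[
\theta: \Etil(R^{\flat\circ}) \to \calE(R^\circ).
\]
If $Q_j' \in \calE(R^\circ)$ is any lift of $Q_j$ modulo $\varpi^\flat$, then
\begin{equation} \label{eq:theta}
\theta(Q) \equiv p^j Q_j' \pmod{\varpi^{j+1}}.
\end{equation}

The groups $T(R^{\flat\circ})$ and $\Ehat(R^{\flat\circ\circ})$ are uniquely $p$-divisible, so we may view them as subgroups of $\Etil(R^{\flat\circ})$. On the first, $\theta$ is given by $\sharp$. On the second, $\theta$ is continuous by \eqref{eq:theta} and takes values in the kernel of reduction. We put
\[
\lambda = \log \circ\, \theta: \Ehat(R^{\flat\circ\circ}) \to \frakg \otimes_K R.
\]
\end{defn}

\begin{defn} \label{D:teich}
For $\kappa$ a perfect field containing $k$, equip $F \otimes_k \kappa$ with the multiplicative norm for which a $k$-basis of $\kappa$ is orthonormal. The completed fraction field $F_\kappa$ is perfectoid. Let $K_\kappa$ be its untilt over $K$.

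Let $z$ be a point of the scheme $\Etil$, and choose $Q \in \Etil(\kappa)$ lying over $z$ for some $\kappa$. The point of $E^\circ$ underlying $\theta(Q) \in \calE(\frako_{K_\kappa})$ depends only on $z$, by functoriality. We denote it by $[z]$ and call it a \emph{Teichm\"uller point}.
\end{defn}

\begin{lemma} \label{L:recognize}
Let $L$ be a perfectoid field over $K$ and let $Q \in \Etil(\frako_{L^\flat})$. Let $z \in \Etil$ be the image of the closed point, and let $Z$ be the closure of the image of $z$ in $\Ebar$. If $Q_0 \in Z(L^\flat)$, then $\theta(Q)$ lies over $[z]$.
\end{lemma}
\begin{proof}
The point $Q_0$ embeds the local ring $k(Z)$ into $\frako_{L^\flat}$, so this field is trivially valued. Its algebraic closure $\kappa$ in $L^\flat$ is perfect and trivially valued, and $Q \in \Etil(\kappa)$. By Remark~\ref{R:orthonormal}, $F_\kappa$ embeds isometrically into $L^\flat$. The claim follows by functoriality of $\theta$.
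\end{proof}

\begin{theorem} \label{T:limit points}
Let $\Gamma \subseteq E(K)$ be a subgroup with $\dim_\QQ (\Gamma \otimes \QQ) < \infty$. Assume either that $\Gamma \subseteq \calE(\frako_K)$ or that $|K^\times| = \RR_{>0}$. Then every point $x$ of the closure of $\Gamma$ in $E^{\an}$ has the form $[z] + a$ with $z \in \Etil$ and $a \in E(K)$.
\end{theorem}
\begin{proof}
We assume that $|K^\times| = \RR_{>0}$. In the other case, omit the terms $t^r$ and use Remark~\ref{R:value group}. We have
\[
\Etil(F) = \Etil(k) \oplus \Ehat(\frakm_F) \oplus t^{\RR^n}.
\]
Setting $\theta(t^r) = (t^r)^\sharp$ extends $\theta$ to a surjection $\Etil(F) \to E(K)$. Its kernel is the $p$-adic Tate module of $E$, which is finitely generated over $\ZZ_p$. The projection of this kernel to $\Ehat(\frakm_F)$ vanishes modulo $\varpi^\flat$, so it is continuous and hence $\ZZ_p$-linear. The projection of $\theta^{-1}(\Gamma)$ therefore lies in the $\QQ_p$-span of finitely many points $h_1,\dots,h_N$. In Definition~\ref{D:V}, take $H_0 = \Ehat^N$ and $h = (h_1,\dots,h_N)$.

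Choose an ultrafilter and points $P_i \in \Gamma$ converging to $x$, and lift them to points $\widetilde{P}_i \in \Etil(F)$. The tropicalization map $E^{\an} \to \RR^n$ is continuous, so the components of the $\widetilde{P}_i$ in $\RR^n$ converge to some $r$. The initial terms of $\widetilde{P}_i - t^r$ are admissible points of $\Ebar$. By Theorem~\ref{T:moving}, there is a small family $(v_i)$ which moves them into the closure of their center. By Lemma~\ref{L:V}(a), the $v_i$ converge to some $v \in \Ehat(\frakm_F)$. Put
\[
Q = \lim (\widetilde{P}_i - t^r - v_i) \in \Etil(\frako_{F'}).
\]

Let $L$ be the ultrapower of $K$. The formula for addition in the tilt converges uniformly on bounded sets, so $\sharp$ induces an isometric embedding $F' \to L^\flat$. The map $\theta$ commutes with limits: this is clear on $T$, and follows from \eqref{eq:theta} on $\Etil(\frako_F)$. Thus in $E(L)$ we have
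\[
\lim P_i = \theta(Q) + \theta(t^r + v).
\]
The left side lies over $x$, and $\theta(Q)$ lies over a Teichm\"uller point by Lemma~\ref{L:recognize}.
\end{proof}

\section{Special subvarieties}
\label{sec:special}

We now introduce the subgroups which replace algebraic subgroups in the analytic setting. Throughout \S\ref{sec:special}, let $B$ be a semiabelian subvariety of $\Ebar$.

\begin{defn} \label{D:special}
The \emph{tube} $\Omega_B$ is the inverse image of $B$ under the reduction map $E^\circ \to \Ebar$. It is an open subgroup of $E^\circ$. Let $H_B$ be the intersection of the kernels of all analytic homomorphisms $\Omega_B \to \GG_a^{\an}$. A \emph{special subvariety} is a translate of some $H_B$ by a torsion point of $E$.
\end{defn}

\begin{lemma} \label{L:special}
The group $H_B$ is the kernel of an analytic homomorphism $\Omega_B \to (\GG_a^{\an})^c$ with surjective derivative, for some $c \geq 0$. In particular, it is a closed subgroup of $\Omega_B$, smooth as a rigid space, and it contains every torsion point of $\Omega_B$.
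\end{lemma}
\begin{proof}
It suffices to show that a homomorphism $\ell: \Omega_B \to \GG_a^{\an}$ with zero derivative is zero. The group $\Omega_B(K)$ is the sum of the kernel of reduction and $\theta(\Btil(k))$. The function $\ell$ vanishes near $0$, hence on the kernel of reduction, where $p^jP \to 0$ for every $P$. The group $\theta(\Btil(k))$ is $p$-divisible, and it lies in the compact subset of $\Omega_B$ consisting of points which lie in $B$ modulo $\varpi$. Its image under $\ell$ is thus bounded and $p$-divisible, hence zero.
\end{proof}

The next lemma supplies enough homomorphisms to bound $H_B$ from above.

\begin{lemma} \label{L:integrate}
Let $W \subseteq \frakg$ be a $K$-subspace containing $\lambda(\Bhat(\frakm_F))$ and $\log \theta(T_p B)$. Then $\Lie H_B \subseteq W$.
\end{lemma}
\begin{proof}
Let $\omega$ be a linear form on $\frakg$ which kills $W$. We construct a homomorphism $\ell: \Omega_B \to \GG_a^{\an}$ with derivative $\omega$.

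Apply $\omega \circ \lambda$ to the tautological point of $\Bhat$ over a perfectoid closed polydisc of radius less than $1$. The result is an element of $K\langle y_1^{1/p^\infty}, \dots, y_{\dim B}^{1/p^\infty} \rangle$ which vanishes at all $K$-points, hence is zero. Therefore $\omega \circ \lambda$ vanishes on $\Bhat(\frakm_{L^\flat})$ for every perfectoid field $L$ over $K$. If $b \in \Btil(\frako_{L^\flat})$ and $\theta(b)$ is in the kernel of reduction, then $b \in \Bhat(\frakm_{L^\flat}) + T_p B$, so
\begin{equation} \label{eq:well defined}
\omega(\log \theta(b)) = 0.
\end{equation}
The same holds over any perfectoid $K$-algebra, because such an algebra embeds into the product of its completed residue fields.

Now let $R$ be a perfectoid $K$-algebra and let $P$ be an $R$-valued point of $\Omega_B$. By quasicompactness, $P$ lies in $B$ modulo some $\varpi' \in \frakm_K$ dividing $\varpi$. By smoothness, its reduction lifts to a point $b_0 \in B(R^{\flat\circ})$. Multiplication by $p$ is finite \'etale and surjective on the perfection of $B$. After a pro-finite-\'etale extension of $R$, we may thus extend $b_0$ to $b \in \Btil(R^{\flat\circ})$. Put
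\[
\ell(P) = \omega(\log(P - \theta(b))).
\]
By \eqref{eq:well defined}, this is independent of $b$. It therefore defines a global section of the completed structure sheaf on the pro-\'etale site of $\Omega_B$. On a smooth rigid space over $K$, such sections are exactly the analytic functions \cite[Proposition~3.23]{scholze2}. Evaluating the formula on $K$-points shows that $\ell$ is a homomorphism which equals $\omega \circ \log$ near $0$.
\end{proof}

\section{Invariant vector fields}
\label{sec:vector fields}

We next study the functions which vanish at a Teichm\"uller point. The following notation is in force throughout \S\ref{sec:vector fields}.

\begin{defn} \label{D:W}
Fix $z \in \Etil$ and an affinoid domain $U \subseteq E^{\an}$ containing $[z]$. Let $\frakp \subset \calO(U)$ be the prime ideal of functions vanishing at $[z]$. For $w \in \frakg$, let $\partial_w$ be the corresponding translation-invariant derivation. Put
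\[
W = \{w \in \frakg: \partial_w(\frakp) \subseteq \frakp\}.
\]

Let $Z$ be the closure of the image of $z$ in $\Ebar$. The closures of the images of the alternating sum maps $Z^{2N} \to \Ebar$ form an increasing sequence of irreducible varieties. They stabilize at a semiabelian subvariety $B = B(z)$, and $Z$ lies in a coset of $B$. Fix $N \geq 1$ such that $Z^{2N} \to B$ is dominant. Let $\kappa$ be an algebraic closure of $k(Z^{2N})$, and put $L = K_\kappa$. Choose points $Q^{(1)}, \dots, Q^{(2N)} \in \Etil(\kappa)$ lying over $z$ whose initial terms form the generic point of $Z^{2N}$. Let $b$ be their alternating sum, so that $b_0$ is a generic point of $B$.
\end{defn}

Our goal is to check the two hypotheses of Lemma~\ref{L:integrate} for $W$.

\begin{lemma} \label{L:etale}
We have $\log \theta(T_p B) \subseteq W$.
\end{lemma}
\begin{proof}
Take $g \in \Aut(\kappa/k(Z^{2N}))$, let $Q$ be one of the $Q^{(j)}$, and put $\eta = gQ - Q \in T_p \Ebar$ and $w = \log \theta(\eta)$. For each integer $m$, the point $Q + m\eta = g^m Q$ lies over $z$. For $f \in \frakp$, the power series $s \mapsto f(\theta(Q) + \exp(sw))$ thus vanishes at $s = p^j$ for all large $j$. It is therefore zero, so $(\partial_w f)(\theta(Q)) = 0$. This shows that $w \in W$. Taking alternating sums gives $\log\theta(gb - b) \in W$.

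Choose $b' \in \Btil(\kappa)$ with $b'_0 = b_0$. Then $b - b'$ is defined over $k$, so $gb - b = gb' - b'$. Since $B$ is irreducible, the absolute Galois group of $k(B)$ permutes the possible choices of $b'$ transitively. It thus maps onto $T_p B$ by $g \mapsto gb' - b'$. The image of $\Aut(\kappa/k(Z^{2N}))$ in this Galois group has finite index, because $k(Z^{2N})$ is finitely generated over $k(B)$. Hence $\log \circ\, \theta$ maps a subgroup of finite index in $T_p B$ into $W$, which suffices.
\end{proof}

\begin{lemma} \label{L:arcs}
Let $Q \in \Etil(\kappa)$ lie over $z$. Let $\varphi \in \Ehat(y\kappa[[y]])$ be an arc such that $Q_0 + \varphi \in Z(\kappa[[y]])$. Then $\lambda(\varphi(c)) \in W \otimes_K L$ for all $c \in \frakm_F$.
\end{lemma}
\begin{proof}
By the Dieudonn\'e--Manin classification, there are a power $q$ of $p$, formal groups $H_\mu$ over $\FF_q$ indexed by finitely many positive integers $\mu$, and an isogeny $\iota: \prod_\mu H_\mu \to \Ehat$ over $k$, such that the $q$-Frobenius endomorphism of $H_\mu$ is $p^\mu$. For some $e \geq 0$, we can write $p^e \varphi = \sum_\mu \iota(\varphi_\mu)$ with $\varphi_\mu \in H_\mu(y\kappa[[y]])$. Put $\lambda_\mu = p^{-e} \lambda \circ \iota|_{H_\mu}$.

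Let $R^\flat = F \widehat{\otimes}_{\FF_q} \kappa$, normed so that an $\FF_q$-basis $(e_j)$ of $\kappa$ is orthonormal over $F$. This is a perfect uniform Banach algebra, so it has an untilt $R$ over $K$. By reduction modulo $\varpi$, the $e_j^\sharp$ form an orthonormal basis of $R$. For $m \geq 0$, let $\rho_m: R \to L$ be the untilt of the $F$-algebra homomorphism
\[
\rho_m^\flat: R^\flat \to F_\kappa, \qquad a \otimes u \mapsto a u^{q^{-m}}.
\]
Let $\delta_\mu \in H_\mu(R^{\flat\circ\circ})$ be obtained from $\varphi_\mu$ by placing its coefficients in the second factor and substituting $c \otimes 1$ for $y$. In $H_\mu(\frakm_{F_\kappa})$, we have
\[
\varphi_\mu(c^{q^m}) = p^{\mu m} \rho_m^\flat(\delta_\mu),
\]
since multiplication by $p^{\mu m}$ raises $\FF_q$-rational coordinates to the power $q^m$. Putting $\Phi_\mu = \lambda_\mu(\delta_\mu) \in \frakg \otimes_K R$, we obtain
\begin{equation} \label{eq:expansion}
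w_m := \lambda(\varphi(c^{q^m})) = \sum_\mu p^{\mu m} \rho_m(\Phi_\mu).
\end{equation}
By the case $m=0$, it suffices to show that every $\Phi_\mu$ lies in $W \otimes_K R$. Suppose not, and let $\mu$ be the least index for which this fails. Write $\overline{w}$ for the image of $w \in \frakg \otimes L$ in $(\frakg/W) \otimes L$. Then $w_m \to 0$ and $|\overline{w}_m| = O(|p|^{\mu m})$.

Put $P = \theta(Q)$, take $f \in \frakp$, and write $df_P$ for the $L$-linear form $w \mapsto (\partial_w f)(P)$. The series
\[
f(P + \exp w) = \sum_{j \geq 0} \frac{(\partial_w^j f)(P)}{j!}
\]
converges near $0$ and vanishes on $W \otimes L$. Hence
\[
f(P + \exp w) = df_P(w) + O(|w| \, |\overline{w}|).
\]
By Lemma~\ref{L:recognize}, the point $\theta(Q + \varphi(c^{q^m}))$ lies over $[z]$. For large $m$ it equals $P + \exp w_m$, so $df_P(w_m) = o(|p|^{\mu m})$. Comparing with \eqref{eq:expansion} gives $df_P(\rho_m(\Phi_\mu)) \to 0$.

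Write $\Phi_\mu = \sum_j u_j \otimes e_j^\sharp$ with $u_j \in \frakg$ tending to $0$, and put $a_j = df_P(u_j)$. We have shown that
\[
\sum_j a_j (e_j^{q^{-m}})^\sharp \to 0 \qquad (m \to \infty).
\]
If the $a_j$ are not all zero, scale them to have maximum norm $1$ and reduce to the residue field of $L$. This gives a nontrivial finite relation $\sum_j \overline{a}_j e_j^{q^{-m}} = 0$, valid for all large $m$. But the $e_j$ are linearly independent over $\FF_q$, so the Moore determinant formed from consecutive values of $m$ is nonzero. Hence all $a_j$ vanish. As $f \in \frakp$ was arbitrary, all $u_j$ lie in $W$, a contradiction.
\end{proof}

\begin{cor} \label{C:formal}
We have $\lambda(\Bhat(\frakm_F)) \subseteq W$.
\end{cor}
\begin{proof}
Every point of $\Bhat(\frakm_F)$ is a sum of points on the coordinate axes. It thus suffices to treat $\psi(c)$ for $\psi \in \Bhat(yk[[y]])$ and $c \in \frakm_F$.

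The arc $b_0 + \psi$ defines an embedding $k(B) \to \kappa[[y]]$ which reduces to the inclusion. For large $e$, the compositum $k(Z^{2N}) k(B)^{1/p^e}$ is separably generated over $k(B)^{1/p^e}$. By Hensel's lemma, our embedding extends to an embedding of this compositum into $\kappa[[y^{1/p^e}]]$ which again reduces to the inclusion. This expresses $\psi(y)$ as the alternating sum of arcs $\varphi^{(j)}(y^{1/p^e})$ such that $Q^{(j)}_0 + \varphi^{(j)}$ lies in $Z$. By Lemma~\ref{L:arcs}, $\lambda(\psi(c))$ belongs to $(W \otimes L) \cap \frakg = W$.
\end{proof}

\begin{theorem} \label{T:vector fields}
The ideal $\frakp$ is stable under $\partial_w$ for all $w \in \Lie H_{B(z)}$. Moreover, if $[z]$ is not a $K$-point, then $W \neq 0$.
\end{theorem}
\begin{proof}
The first assertion follows from Lemma~\ref{L:integrate}, Lemma~\ref{L:etale}, and Corollary~\ref{C:formal}. If $[z]$ is not a $K$-point, then $Z$ is not a point, so $B \neq 0$. The torsion points of $\Btil(k)$ of order prime to $p$ then map under $\theta$ to infinitely many points of $H_B$. These lie in a compact subset of $\Omega_B$, as in the proof of Lemma~\ref{L:special}. Hence $H_B$ has positive dimension.
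\end{proof}

\section{Torsion points}
\label{sec:torsion}

We now deduce the main results. Throughout \S\ref{sec:torsion}, let $K$ be a complete algebraically closed extension of $\QQ_p$, and let $G$ be a semiabelian variety over $K$.

\begin{defn}
We say that $G$ has \emph{good reduction} if its abelian quotient extends to an abelian scheme over $\frako_K$. By properness of the dual abelian scheme, $G$ then has the form $E$ of Definition~\ref{D:E}. In particular, its special subvarieties are defined.
\end{defn}

\begin{theorem} \label{T:main}
Suppose that $G$ has good reduction. Let $U \subseteq G^{\an}$ be an affinoid domain, and let $X \subseteq U$ be the zero locus of $f_1,\dots,f_m \in \calO(U)$. Then there exist $\epsilon > 0$, finitely many affinoid domains $U_j \subseteq U$, and special subvarieties $Y_j$ with the following properties.
\begin{enumerate}
\item[(a)]
Each $Y_j \cap U_j$ is a closed analytic subvariety of $U_j$ contained in $X$.
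\item[(b)]
Every torsion point $P \in U$ with $\max_l |f_l(P)| < \epsilon$ lies in some $Y_j \cap U_j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $G = E$. Since $U \cap E^\circ$ is a finite union of affinoid domains and contains all torsion points of $U$, we may assume that $U \subseteq E^\circ$. Let $C$ be the closure of the set of torsion points of $U$, and take $x \in C \cap X$.

By Theorem~\ref{T:limit points}, $x = [z] + a$, and necessarily $a \in E^\circ(K)$. Put $B = B(z)$. The reduction of $x$ lies in a coset of $B$. The tube of this coset is an open neighborhood of $x$ in $E^\circ$, so it equals $\tau + \Omega_B$ for some torsion point $\tau$. By Lemma~\ref{L:special}, the special subvariety $Y_x = \tau + H_B$ is closed in this tube and contains all of its torsion points. It therefore contains $x$.

Choose an affinoid neighborhood $U_x$ of $x$ in $U$ which lies in $\tau + \Omega_B$. Let $\frakp \subset \calO(U_x)$ be the ideal of $x$, and let $D$ be its zero locus. Then $D \subseteq X \cap Y_x$. By Theorem~\ref{T:vector fields}, translated by $a$, the ideal $\frakp$ is stable under $\Lie H_B$. By Taylor expansion, $D$ contains a neighborhood in $Y_x$ of each of its $K$-points. Since $D$ is irreducible and $Y_x \cap U_x$ is smooth, $D$ is a connected component of $Y_x \cap U_x$. Shrink $U_x$ to avoid the other components. Then $Y_x \cap U_x$ lies in $X$ and contains every torsion point of $U_x$.

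By compactness, the interiors in $U$ of finitely many $U_x$ cover $C \cap X$. Their complement in $C$ is compact and disjoint from $X$, so $\max_l |f_l|$ has a positive lower bound $\epsilon$ there.
\end{proof}

\begin{cor} \label{C:analytic TV}
Suppose that $G$ has good reduction. For any affinoid domain $U \subseteq G^{\an}$ and any $f \in \calO(U)$, there exists $\epsilon > 0$ such that every torsion point $P \in U$ satisfies either $f(P) = 0$ or $|f(P)| \geq \epsilon$.
\end{cor}

\begin{remark}
If $G$ is a torus, then $B$ lifts to a subtorus. The logarithms of the characters trivial on this subtorus cut out $H_B$, so special subvarieties are locally torsion cosets. In general, we do not claim that the pieces $Y_j \cap U_j$ are closed analytic subvarieties of all of $U$. The proof gives no explicit value for $\epsilon$.
\end{remark}

To handle arbitrary reduction, we use Raynaud uniformization.

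\begin{lemma} \label{L:uniformization}
There exist a semiabelian variety $E$ with good reduction and a discrete finitely generated subgroup $M \subset E(K)$ such that $G^{\an} \cong E^{\an}/M$, the quotient map being a local isomorphism. The torsion points of $G$ lie in a compact subset of $G^{\an}$.
\end{lemma}
\begin{proof}
For an abelian variety $A$, see \cite{bosch-lutkebohmert}. There it is also shown, through the uniformization of the dual of $A$, that the pullback to $E^{\an}$ of an extension of $A$ by $\GG_m$ comes from the abelian quotient of $E$. This gives the semiabelian case by pullback. Every torsion point lifts to a point whose tropicalization lies in a fixed fundamental parallelepiped for $M$ in its real span. The inverse image of this parallelepiped in $E^{\an}$ is compact.
\end{proof}

\begin{theorem} \label{T:cosets}
Assume that $|K^\times| = \RR_{>0}$. Let $\Gamma \subseteq G(K)$ be a subgroup with $\dim_\QQ(\Gamma \otimes \QQ) < \infty$, and let $x$ lie in the closure of $\Gamma$ in $G^{\an}$.
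\begin{enumerate}
\item[(a)]
If $x$ is not a $K$-point, then for every affinoid domain $U$ containing $x$, the ideal of $x$ in $\calO(U)$ is stable under $\partial_w$ for some nonzero $w \in \Lie G$.
\item[(b)]
The Zariski closure of $x$ in $G$ is a translate of a semiabelian subvariety.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), we may replace $U$ by an affinoid neighborhood of $x$ in $U$ which lifts isomorphically to $E^{\an}$, with $E$ as in Lemma~\ref{L:uniformization}. The inverse image of $\Gamma$ in $E(K)$ again has finite rank. The claim now follows from Theorem~\ref{T:limit points} and Theorem~\ref{T:vector fields}.

For (b), let $X$ be the Zariski closure of $x$. After dividing $G$ by the identity component of the stabilizer of $X$, we may assume that this stabilizer is finite. We must then show that $x$ is a $K$-point. If it is not, apply (a) to an affinoid domain inside an affine open subset of $G$. The ideal of $X$ in this open subset is then stable under some $\partial_w \neq 0$. By Taylor expansion, for all sufficiently small $s \in K$, translation by $\exp(sw)$ carries a nonempty affinoid domain of $X$ into $X$. Such a domain is Zariski dense in $X$, so the stabilizer is infinite, a contradiction.
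\end{proof}

\begin{remark} \label{R:discrete}
If torsion points $P_i$ converge in $G^{\an}$ to a $K$-point $P$, then $P_i = P$ for almost all $i$. This is because the exponential of a small ball is an open torsion-free subgroup of $G(K)$.
\end{remark}

\begin{cor} \label{C:any reduction}
Assume that $|K^\times| = \RR_{>0}$. Let $U \subseteq G^{\an}$ be an affinoid domain, and let $X$ be the zero locus of $f_1,\dots,f_m \in \calO(U)$. Suppose that for every $\epsilon>0$, infinitely many torsion points $P \in U$ satisfy $\max_l |f_l(P)| < \epsilon$. Then $X$ contains a nonempty closed analytic subvariety of $U$ which is tangent to a nonzero translation-invariant vector field.
\end{cor}
\begin{proof}
Choose a sequence of distinct torsion points along which all $f_l$ tend to $0$. Its limit along a nonprincipal ultrafilter lies in $X$, and is not a $K$-point by Remark~\ref{R:discrete}. Apply Theorem~\ref{T:cosets}(a).
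\end{proof}

\begin{defn}
Let $X$ be a closed subvariety of $G$. By Lemma~\ref{L:uniformization}, the torsion points are covered by finitely many affinoid domains $U_j$, each lying in an affine open subset of $G$. Choose generators $f_{j,l}$ of the ideal of $X$ in these open subsets. The \emph{distance} $d(P,X)$ from a torsion point $P$ to $X$ is the maximum of $|f_{j,l}(P)|$ over all $j,l$ with $P \in U_j$. Up to bounded factors, this is independent of the choices and agrees with the usual definition by integral models.
\end{defn}

\begin{theorem} \label{T:algebraic}
Let $G$ be any semiabelian variety over $K$ and let $X$ be a closed subvariety. Then there exists $\epsilon > 0$ such that every torsion point $P$ satisfies either $P \in X$ or $d(P,X) \geq \epsilon$.
\end{theorem}
\begin{proof}
Enlarging $K$ changes neither the torsion points nor their distances to $X$, so we may assume that $|K^\times| = \RR_{>0}$. Suppose that $P_1, P_2, \dots$ are torsion points outside $X$ with $d(P_i, X) \to 0$. Their limit $x$ along a nonprincipal ultrafilter lies in $X^{\an}$. By Theorem~\ref{T:cosets}(b), the Zariski closure of $x$ is a coset $a + G_1 \subseteq X$. The images of the $P_i$ in $G/G_1$ are torsion points converging to the image of $a$. By Remark~\ref{R:discrete}, $P_i \in a + G_1$ for almost all $i$, a contradiction.
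\end{proof}

\section{Two examples}

We finish by showing that Theorem~\ref{T:main} requires both nonalgebraic special subvarieties and a hypothesis on the reduction.

\begin{example} \label{exa:nonalgebraic}
Let $B$ be an ordinary elliptic curve over $k$. It has uncountably many lifts to $\frako_K$, so we may choose three whose generic fibers $E_1, E_2, E_3$ are pairwise nonisogenous. Put $E = E_1 \times E_2 \times E_3$, and embed $B$ diagonally into $\Ebar = B^3$.

The inclusion $\Bhat \to \Ehat$ is a homomorphism of formal tori, so it lifts uniquely to $\frako_K$. By \eqref{eq:theta}, $\theta(\Bhat(\frakm_F))$ lies in the lifted subtorus, so $\lambda(\Bhat(\frakm_F))$ lies in a line. Since $T_p B \cong \ZZ_p$ and $\log \circ\, \theta$ is continuous on it, $\log\theta(T_p B)$ also lies in a line. By Lemma~\ref{L:integrate}, $\dim H_B \leq 2$.

Consider the torsion points of order prime to $p$ which reduce into $B$. As in the proof of Theorem~\ref{T:vector fields}, infinitely many of them lie in one affinoid domain $U \subseteq \Omega_B$, and hence in the proper analytic subvariety $X = H_B \cap U$. Each of these points is determined by any one of its three coordinates. On the other hand, any coset of a proper abelian subvariety of $E$ has a constant coordinate. Thus the torsion points of $X$ do not lie on finitely many proper algebraic cosets.
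\end{example}

\begin{example} \label{exa:toric}
Choose $q \in K$ with $0 < |q| < 1$ and put $u = 1+p^2$. The quotient of $(\GG_m^2)^{\an}$ by the lattice generated by $(q,u)$ and $(u,q)$ is an abelian surface $G$, because the period matrix is symmetric and its matrix of valuations is positive definite. The region
\[
U = \{|q|^{1/2} \leq |z_1| \leq 1,\ |z_2| = 1\}
\]
embeds into $G^{\an}$ as an affinoid domain. For $j \geq 1$, put $r_j = p^j/(2p^j+1)$ and $P_j = (q^{r_j}, u^{r_j})$. Here the first coordinate is any choice of root, and the second is defined by the binomial series. Each $P_j$ is a torsion point of $G$ lying in $U$. The values of $z_2 - 1$ at the $P_j$ are nonzero and tend to $0$, because $r_j \to 0$ in $\ZZ_p$. Hence Corollary~\ref{C:analytic TV} fails for $G$.
\end{example}

\end{document}
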